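\documentclass[11pt]{article}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\one}{\mathbf 1}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}}
\title{Mott's Formula at Every Low Frequency:\\
The Limit in Two Dimensions and the Order in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the ac conductivity $\bar\sigma(\nu)$ of the Anderson model on
$\Z^d$, with an optional finite cross-section, at a Fermi energy in the region
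of complete localization. In two dimensions, and on wires of any width, we
prove that $\bar\sigma(\nu)/(\nu^2\log^{d+1}(1/\nu))$ converges to an explicit
constant as $\nu\downarrow0$. In every dimension, if the density of states is
positive, this ratio lies between two positive constants for all small $\nu$,
with no exceptional frequencies. The limit comes from a perturbation of the
potential that rescales the tunnelling amplitude between two wells and leaves
both wells unchanged.
\end{abstract}

\tableofcontents

\section{Introduction}

An Anderson insulator carries no direct current, but it absorbs energy from an
alternating field. Mott \cite{Mott} attributed the absorption at a low
frequency $\nu$ to pairs of wells whose levels lie near the Fermi energy and
whose tunnelling amplitude is comparable to $\nu$. Such wells are a distance of
order $R=\log(1/\nu)$ apart. The squared dipole moment contributes $R^2$, and
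the possible partners of a given well fill a sphere of area $R^{d-1}$. The
resulting law $\sigma(\nu)\sim C\nu^2R^{d+1}$ is Mott's formula.

Berezinskii \cite{Ber} derived the law for a weakly disordered line by summing
diagrams. Kirsch--Lenoble--Pastur \cite{KLP} gave a heuristic derivation in any
dimension, and Ivanov--Skvortsov--Ostrovsky--Fominov \cite{ISOF} included the
fluctuations of the tunnelling amplitude on the line. The strongest published
theorem that we know is due to Klein--Lenoble--M\"uller \cite{KLM}. They defined
the conductivity measure and proved the upper bound $C\nu^2R^{d+2}$. Their
estimate counts the partners in a ball. They questioned Mott's restriction to a
sphere, and they gave no lower bound.

To justify the sphere at a prescribed frequency, one must count the sites where
$-\log|G(0,x)|$ lies within $O(1)$ of $R$, where $G$ is the Green function.
A law of large numbers does not determine this count. For the analogous count
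in first-passage percolation, Damron--Hanson--Lam \cite{DHL} proved the order
$R^{d-1}$ for most $R$; their bound for all $R$ loses logarithms and assumes
curvature of the limit shape. The lattice is a second obstacle. If
$-\log|G(0,x)|$ were equal to $\|x\|_1$, the normalized count would oscillate
periodically in $R$. We overcome the first obstacle in every dimension and the
second for $d\le2$.

Our starting point is an idea that Yin \cite[Sections~3.3, 3.5 and~10]{Yin}
uses to bound the localization length of the block Anderson model, building on
Drogin \cite{Drogin} and on the fluctuation method of Schenker \cite{Sch}.
One perturbs the potential so that the logarithmic growth of a solution moves
by a prescribed amount while its boundary data stay fixed. A bound on the cost
of the perturbation then prevents the growth from concentrating. We construct
such a stretch without transfer matrices, so that it is available in the
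plane. As in Kunz--Souillard \cite{KS}, the solution replaces the potential as
the integration variable. We compare two opposite stretches, following Pfister
\cite{Pf}, and freeze them near singular sites, following
Ioffe--Shlosman--Velenik \cite{ISV} and Richthammer \cite{Ri}.

For the level sets we combine Kneser's inequality for parallel sets \cite{Kn}
with a shape theorem in the manner of Alexander \cite{Al} and Talagrand
\cite{Ta}. The passage to finite volume and the use of Minami's estimate
\cite{Mi} follow \cite{KLM}.

\subsection{The model}

Let $\mathbb F$ be a finite connected graph, possibly a point, and let $A$ be
the adjacency operator of the product graph $\X=\Z^d\times\mathbb F$. We study
\begin{equation}\label{eq:model}
 H=A+V\quad\text{on }\ell^2(\X).
\end{equation}
The $V_x$ are independent, with a common density $\rho$ that is positive and
$C^2$ on a compact interval $[V_-,V_+]$ and vanishes elsewhere. The uniform law
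is an example. Outside Section~\ref{sec:stretch} we use only that $\rho$ has
compact support and bounded variation.

Differences of sites are taken in the $\Z^d$ component, and $|\cdot|$ is the
supremum norm. Write $G(\zeta)=(H-\zeta)^{-1}$. As in \cite{KLM}, we fix a Fermi
energy $E$ in the region of complete localization: for some open interval
$I\ni E$ and some $s\in(0,1)$,
\begin{equation}\label{eq:FM}
 \E|G(x,y;\zeta)|^s\le Ce^{-c|x-y|},\qquad \Re\zeta\in I,\quad\Im\zeta\ne0.
\end{equation}
This holds, for example, at all energies when the disorder is large
\cite{AM,AW}.

\paragraph{Notation.}
Let $O=\{0\}\times\mathbb F$ be the unit cell and
$B(x,r)=\{y\in\X:|x-y|\le r\}$. The symbols $\E_B,\Prob_B$ denote integration
over the potential in $B$, with the rest fixed. Bounds on them hold almost
surely, uniformly in the fixed values. Constants $C,c>0$ may depend on the
model, on $E$ and on fixed test functions. At scale $r$, an event holds
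\emph{with overwhelming probability} if it fails with probability $O(r^{-D})$
for every $D$. We fix
\[
 p=d+3,\qquad\omega(t)=(1+|t|)^{-p}.
\]

\paragraph{The conductivity.}
Let $\mathsf v=i[H,x_1]$. The velocity correlation measure is the finite,
positive, symmetric measure $\mathcal M$ on $\R^2$ given by
\[
 \int g_1(\lambda)g_2(\lambda')\,d\mathcal M
 =\sum_{o\in O}\E\langle\delta_o,\mathsf v\,g_1(H)\,\mathsf v\,g_2(H)\delta_o\rangle .
\]
The zero-temperature conductivity per cell is
\begin{equation}\label{eq:sigma}
 \bar\sigma(\nu)=\frac\pi\nu\int
 \one\{\lambda\le E<\lambda'\le\lambda+\nu\}\,\frac{d\mathcal M}{\lambda'-\lambda}.
\end{equation}
On $\Z^d$ this is the quantity $\nu^{-1}\Sigma_E([0,\nu])$ of \cite{KLM}.

\paragraph{The constant.}
Put $G=G(E+i0)$ and $T(x,y)=-\log|G(x,y)|$. In Sections~\ref{sec:site}
and~\ref{sec:norm} we show that $G$ and the limits
\[
 n=\lim_{\eta\downarrow0}\frac1\pi\sum_{o\in O}\E\Im G(o,o;E+i\eta),\qquad
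 \gamma(v)=\lim_{k\to\infty}\frac1k\E T(o,o+kv)
\]
exist, and that $\gamma$ extends to a norm on $\R^d$. The number $n$ is the
density of states per cell. Set
\begin{equation}\label{eq:constant}
 \mathcal I=(d+2)\int_{\gamma(u)\le1}u_1^2\,du,\qquad
 C_{\rm M}=\frac\pi{12}\,n^2\mathcal I .
\end{equation}

\subsection{Main results}

\begin{theorem}[Mott's formula in the plane and on wires]\label{thm:limit}
Assume \eqref{eq:FM} and $d\le2$. Then
\[
 \lim_{\nu\downarrow0}\frac{\bar\sigma(\nu)}{\nu^2\log^{d+1}(1/\nu)}=C_{\rm M}.
\]
\end{theorem}

\begin{theorem}[The order at every frequency]\label{thm:order}
Assume \eqref{eq:FM} and $n>0$, and let $d\ge1$. For all sufficiently small $\nu$,
\[
 c\,\nu^2\log^{d+1}(1/\nu)\le\bar\sigma(\nu)\le C\,\nu^2\log^{d+1}(1/\nu).
\]
Moreover, the ratio $\mathfrak r(R)=e^{2R}R^{-d-1}\bar\sigma(e^{-R})$ satisfies
\begin{equation}\label{eq:window}
 \lim_{k\to\infty}\limsup_{R\to\infty}
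 \Bigl|\frac1k\int_R^{R+k}\mathfrak r(t)\,dt-C_{\rm M}\Bigr|=0 .
\end{equation}
\end{theorem}

On $\Z^d$, one has $n>0$ in the interior of the spectrum \cite{HM}.
For $d\ge3$ we do not prove that $\mathfrak r(R)$ converges.
Theorem~\ref{thm:order} still allows a bounded oscillation around $C_{\rm M}$
on a bounded scale in $R$.

\paragraph{Organization of the paper.}
Section~\ref{sec:strategy} states three component estimates and deduces both
theorems. Section~\ref{sec:site} varies a single potential, and
Section~\ref{sec:norm} constructs the norm $\gamma$.
Sections~\ref{sec:level}, \ref{sec:stretch} and~\ref{sec:two} prove the
component estimates.

\section{Proof strategy}\label{sec:strategy}

\subsection{Resonant pairs}
Write $G(y,y)=(V_y-a_y)^{-1}$. A well at $y$ has its level at $E$ when
$V_y=a_y$. Define
\[
 w_y=\rho(a_y),\qquad\xi_y=\log\|G\delta_y\|,\qquad
 S(o,z)=T(o,z)+\xi_o+\xi_z .
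\]
The tunnelling amplitude between wells at $o$ and $z$ will be $e^{-S(o,z)}$.
We count the pairs, weighted by their squared dipole moment, with the measure
\begin{equation}\label{eq:mu}
 \mu_R=R^{-d-1}\sum_{o\in O}\sum_{z\in\X}z_1^2\,
 \E\bigl[w_ow_z\,\delta_{S(o,z)-R}\bigr].
\end{equation}
A \emph{limit point} is a vague limit of $\mu_R$ along a sequence $R\to\infty$.

\subsection{From long windows to bounded windows}
The function $T$ behaves like a first-passage time. Its shape theorem gives the
mass of $\mu_R$ on windows of length $R^{0.95}$. Successive level sets of
$T(o,\cdot)$ are almost parallel sets for $\gamma$, so Kneser's inequality
compares the mass of adjacent windows. The errors are summable over dyadic
lengths, and we reach windows of large constant length.

\subsection{The stretch}
Let $\psi=G\delta_z$. If $h$ is finitely supported away from $z$, then $e^h\psi$
is the corresponding Green function for a modified potential. The potential
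changes only where $h$ is not constant. Taking $h=\tau$ near $o$ therefore
shifts $T(o,z)$ by $-\tau$ and leaves both wells unchanged. After the singular
sites have been frozen, the cost is of order $\sum|\nabla h|^2$. For $d\le2$
this can be made arbitrarily small, which removes the lattice oscillation.

\subsection{Component estimates and proof of the main results}

\begin{proposition}[Level sets]\label{prop:level}
We have $\sup_{R\ge1}\int\omega\,d\mu_R<\infty$. There are numbers
$\epsilon_k\to0$ such that every limit point $\mu$ satisfies
\[
 \bigl|k^{-1}\mu([t,t+k])-n^2\mathcal I\bigr|\le\epsilon_k,\qquad t\in\R,\quad k\ge1 .
\]
\end{proposition}

\begin{proposition}[Translation invariance]\label{prop:stretch}
If $d\le2$, every limit point is translation invariant.
\end{proposition}

\begin{proposition}[Reduction to two levels]\label{prop:two}
Let $\mathsf K(t)=e^{-2t}\sqrt{(1-4e^{-2t})_+}$. As $R\to\infty$,
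\[
 \mathfrak r(R)=\pi\int\mathsf K\,d\mu_R+o(1).
\]
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:limit} and~\ref{thm:order}]
Every sequence $R\to\infty$ has a subsequence along which $\mu_R$ tends to a
limit point $\mu$. Since $\mathsf K$ is continuous and $\mathsf K=o(\omega)$ at
infinity, $\mathfrak r(R)\to\pi\int\mathsf K\,d\mu$ along it. Note that
\[
 \int\mathsf K(t)\,dt=\int_0^{1/2}u\sqrt{1-4u^2}\,du=\frac1{12}.
\]
For $d\le2$, Propositions~\ref{prop:level} and~\ref{prop:stretch} give
$\mu=n^2\mathcal I\,dt$. This proves Theorem~\ref{thm:limit}.

For general $d$, the upper bound follows from $\mathsf K\le C\omega$. For the
lower bound, fix $k$ with $\epsilon_k<n^2\mathcal I/2$ and use that
$\mathsf K>0$ on $[1,1+k]$. Finally, $\mu_{R+u}$ is a translate of $\mu_R$
times $1+o(1)$. Along the subsequence, the mean in \eqref{eq:window} therefore
tends to $\pi\int\mathsf K(t)\,k^{-1}\mu([t,t+k])\,dt=C_{\rm M}+O(\epsilon_k)$.
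\end{proof}

\section{Variation of a single potential}\label{sec:site}

\subsection{The Green function at the Fermi energy}
We use the standard a priori bound \cite{AM}, \cite[Chapter~8]{AW}. For
$0<s<1$, the resolvent on any finite graph $\Lambda$, or on $\X$ when
$\Im\zeta\ne0$, satisfies
\begin{equation}\label{eq:apriori}
 \E_{\{x,y\}}|G_\Lambda(x,y;\zeta)|^s\le C_s .
\end{equation}
Let $\Lambda$ be a box with Dirichlet or periodic boundary conditions. For
$x,y\in\Lambda$, the difference $G(x,y;\zeta)-G_\Lambda(x,y;\zeta)$ is a sum of
products $\pm G(x,u';\zeta)G_\Lambda(u,y;\zeta)$ over boundary edges. After
halving $s$, Cauchy--Schwarz gives
\begin{equation}\label{eq:box}
 \E|G(x,y;\zeta)-G_\Lambda(x,y;\zeta)|^s\le Ce^{-c\operatorname{dist}(x,\Lambda^c)},
 \qquad\Re\zeta\in I .
\end{equation}
Hence $G(x,y;E+i\eta)$ converges in probability to a real symmetric kernel
$G(x,y)$, which is also the almost sure limit along growing boxes. The bounds
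\eqref{eq:FM}, \eqref{eq:apriori} and \eqref{eq:box} pass to the limit. So do
the equation $(H-E)G=1$ and all resolvent identities with finitely many terms.

Take $\Lambda=B(x,\ell)$ and extend $G_\Lambda$ by zero. Then
$G(x,y)-G_\Lambda(x,y)=-\sum G_\Lambda(x,u)G(u',y)$, summed over the edges
$(u,u')$ leaving $\Lambda$. The first factor depends only on $V_\Lambda$, and
the second obeys \eqref{eq:apriori}. After halving $s$ again,
\begin{equation}\label{eq:cond}
 \E_{B(x,\ell+1)\cup\{y\}}|G(x,y)-G_{B(x,\ell)}(x,y)|^s\le Ce^{-c\ell}
 \qquad\text{for all }y .
\end{equation}

\begin{lemma}[Nonconcentration]\label{lem:site}
Almost surely $T$ is finite. For all sites $x,y,z$, all $t,\epsilon>0$, $q\ge1$
and finite $B$:
\begin{enumerate}
\item[(i)] $\Prob_{\{y\}}\bigl(T(x,z)>T(x,y)+T(y,z)+t\bigr)\le Ce^{-t}$;
\item[(ii)] if $x\sim y$, then
$\Prob_{B(x,2)}\bigl(|T(x,x)|+|T(z,x)-T(z,y)|>t\bigr)\le Ce^{-ct}$;
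\item[(iii)] $\E_B|T(x,z)-\E_BT(x,z)|^q\le C_q|B|^q$;
\item[(iv)] $\E\sup_{|u|\le\epsilon}|\rho(a_y+u)-\rho(a_y)|\le C\epsilon^c$.
\end{enumerate}
\end{lemma}

\begin{proof}
As a function of $V_y$, the entry $G(x,z)$ is fractional linear, with derivative
$-G(x,y)G(y,z)$. Unless it is constant, its logarithmic derivative is
$(V_y-\alpha)^{-1}-(V_y-\beta)^{-1}$, where one term may be absent. Thus
$\Prob_{\{y\}}(|G(x,y)G(y,z)|>e^t|G(x,z)|)\le Ce^{-t}$, which is (i).

For (ii), work in a large box and let $\mathcal S$ consist of $x$ and its
neighbors. The inverse of $G|_{\mathcal S}$ is $Q=H_{\mathcal S}-E-\Sigma$. Here
$\Sigma$ does not depend on $V_{\mathcal S}$, and its row at $x$ vanishes.
By \eqref{eq:apriori} and H\"older, $\E_{B(x,2)}|\det Q|^c\le C$. For
$y\in\mathcal S$, the $(x,y)$ cofactor $P$ of $Q$ is affine in each $V_u$,
$u\in\mathcal S\setminus\{x,y\}$, and the coefficient of their product is
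$\pm1$. Using $\int|aV+b|^{-1/2}\rho(V)\,dV\le C|a|^{-1/2}$ for one variable at a
time, we get $\E_{\mathcal S}|P|^{-1/2}\le C$. With \eqref{eq:apriori} and
Fatou's lemma, this gives $\E_{B(x,2)}e^{c|T(x,y)|}\le C$. Now (i), with middle
point $x$ and then $y$, gives (ii). Induction along paths shows that $T$ is
finite.

For (iii), resample the sites of $B$ one at a time. Each step changes $T$ by at
most two terms of the form $\log|V-\alpha|-\log|V'-\alpha|$. Their moments are
bounded uniformly in $\alpha$. Minkowski and Jensen give (iii).

For (iv), let $y'\sim y$. The variable $a_y$ is fractional linear in $V_{y'}$,
with derivative of modulus $e^{2T(y,y)-2T(y,y')}$. By (ii), this exceeds
$\sqrt\epsilon$ outside probability $C\epsilon^c$. Changing variables gives
$\sup_u\Prob(|a_y-u|\le\epsilon)\le C\epsilon^c$. Integrate against $|d\rho|(u)$.
\end{proof}

The average $\pi^{-1}\E_{\{y\}}\Im G(y,y;E+i\eta)$ is the Poisson integral of
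$\rho$ at a point that tends to $a_y$ in probability. By (iv), $n$ exists and
\begin{equation}\label{eq:dos}
 n=\sum_{o\in O}\E w_o .
\end{equation}

\subsection{Conditioning on a level}
Fix $o\in O$. Let $\Q=\Q_{z,t}$ be the probability measure with density
proportional to $\omega(T(o,z)-t)$. Let $w_y^L,\xi_y^L$ be defined like
$w_y,\xi_y$, with $G_{B(y,L)}$ in place of $G$.

\begin{lemma}[Local variables under $\Q$]\label{lem:tilt}
Uniformly in $z,t,y$, for every $Y\ge0$, finite $B\ne\emptyset$ and $q\ge1$,
\begin{gather}
 \E_\Q Y\le C|B|^{2p}\,\|\E_BY^2\|_\infty^{1/2},\label{eq:tilt}\\
 \|\xi_y\|_{L^q(\Q)}\le C_q,\qquad
 \|\xi_y-\xi_y^L\|_{L^q(\Q)}+\|w_y-w_y^L\|_{L^q(\Q)}\le C_qe^{-c_qL}.
 \label{eq:local}
\end{gather}
The bounds \eqref{eq:local} also hold under $\Prob$.
\end{lemma}

\begin{proof}
Write $T=T(o,z)$. Since $\omega(a)\le\omega(b)(1+|a-b|)^p$,
Lemma~\ref{lem:site}(iii) gives
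\[
 \E_B[Y\omega(T-t)]\le C|B|^p(\E_BY^2)^{1/2}\,\omega(\E_BT-t).
\]
By Jensen, $\E_B\omega(T-t)\ge(1+\E_B|T-t|)^{-p}\ge c|B|^{-p}\omega(\E_BT-t)$.
This proves \eqref{eq:tilt}.

By \eqref{eq:FM} and \eqref{eq:box},
$\E\|G\delta_y-G_{B(y,L)}\delta_y\|^s\le Ce^{-cL}$. Both vectors have norm at
least $c$, because $H$ is bounded. This gives the bounds for $\xi_y$ under
$\Prob$. Together with Lemma~\ref{lem:site}(ii),(iv), it gives the bound for
$w_y$. To pass to $\Q$, apply \eqref{eq:tilt} to $\xi_y^1$ and to the
differences between radii $L$ and $L+1$, and sum.
\end{proof}

\section{The decay norm}\label{sec:norm}

\begin{proposition}[Shape theorem]\label{prop:shape}
The limit $\gamma$ exists and extends to a norm. For every $D$ and all
$|x-y|\le r$,
\[
 \Prob_{B(x,r^2)}\bigl(|T(x,y)-\gamma(x-y)|>r^{0.9}\bigr)\le C_Dr^{-D}.
\]
\end{proposition}

\begin{proof}
Put $\kappa=\log^2r$. By \eqref{eq:FM} and Lemma~\ref{lem:site}, with
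overwhelming probability all sites within distance $r^3$ of the origin satisfy
\begin{equation}\label{eq:metric}
 \begin{gathered}
 T(x,z)\le T(x,y)+T(y,z)+\kappa,\qquad|T(z,y)-T(z,y')|\le\kappa\quad(y\sim y'),\\
 c|x-y|-\kappa\le T(x,y)\le C\kappa(1+|x-y|).
 \end{gathered}
\end{equation}
For a finite set $\mathcal D$ with $x\in\mathcal D$ and $z\notin\mathcal D$,
Green's identity reads
\[
 G(x,z)=\sum_{u\in\mathcal D,\ u'\notin\mathcal D,\ u\sim u'}
 \bigl[G(x,u')G(u,z)-G(x,u)G(u',z)\bigr].
\]
Hence, within that region, some $u\in\mathcal D$ adjacent to $\mathcal D^c$
satisfies
\begin{equation}\label{eq:geodesic}
 T(x,u)+T(u,z)\le T(x,z)+C\kappa .
\end{equation}

\step{Step 1: chains.}
Let $x\in O$, $|x-z|\le r$ and $\ell=\lceil r^{1/3}\rceil$. Put $y_0=x$. While
$|y_i-z|>\ell$, apply \eqref{eq:geodesic} to $B(y_i,\ell)$. This gives $y_{i+1}$
at distance $\ell$ from $y_i$, with
\begin{equation}\label{eq:chain}
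 T(y_i,z)-T(y_{i+1},z)\ge T(y_i,y_{i+1})-C\kappa\ge c\ell .
\end{equation}
When the construction stops, append $z$. The chain has at most
$M=C\kappa r/\ell$ steps, each of length at most $\ell$. Before the last step,
\eqref{eq:metric} and \eqref{eq:chain} give
$c\ell(j-i)\le C\kappa(1+|y_i-y_j|)$. Thus every ball of radius $3\kappa^2\ell$
contains at most $\kappa^4$ terms of the chain. Call a chain from $x$ to $z$
\emph{admissible} if it has these three properties.

\step{Step 2: concentration.}
Assign to a step $(y,y')$ the cost $-\log|G_{B(y,\kappa^2\ell)}(y,y')|$,
truncated to $[0,\kappa^2\ell]$. By \eqref{eq:box} and \eqref{eq:metric}, with
overwhelming probability all these costs are within $C\kappa$ of $T(y,y')$. Let
$\widetilde T$ be the least cost of an admissible chain. Then
$|T(x,z)-\widetilde T|\le C\kappa M$ with overwhelming probability.

We use Talagrand's convex distance inequality \cite{Ta} in the following form.
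Let $f$ be a function of independent coordinates $V_b$. Suppose that for each
$V$ there are weights with $\sum\alpha_b^2\le\mathsf a$ and
$f(V')\le f(V)+\sum\alpha_b\one\{V_b'\ne V_b\}$ for all $V'$. Then $f$ deviates
from its median by $t$ with probability at most $4e^{-t^2/(4\mathsf a)}$.

Take as coordinates the potentials in blocks of side $\lceil\kappa^2\ell\rceil$.
Let $m_b$ count the steps of an optimal chain whose box meets block $b$. Then
$m_b\le\kappa^4$ and $\sum m_b\le CM$. The weights $\alpha_b=\kappa^2\ell m_b$
apply to $\widetilde T$, with $\mathsf a=C\kappa^9\ell r$. Since
$\E T(x,z)^2\le Cr^2$, we may replace the median by the mean of $T$. Put
$\bar T(v)=\E T(o,o+v)$. Moving a site within its fiber changes the mean by
$O(1)$, so with overwhelming probability
\begin{equation}\label{eq:conc}
 |T(x,z)-\bar T(z-x)|\le r^{3/4}.
\end{equation}

\step{Step 3: the mean.}
By Lemma~\ref{lem:site}, $\bar T(v+v')\le\bar T(v)+\bar T(v')+C$. Also $\bar T$
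is even and $c|v|-C\le\bar T(v)\le C(1+|v|)$. For large $\ell$, define
\[
 \gamma_\ell(v)=\min\Bigl\{\sum c_i\bar T(v_i):\
 c_i\ge0,\ v_i\in\Z^d,\ |v_i|=\ell,\ \sum c_iv_i=v\Bigr\}.
\]
These are norms, uniformly comparable to $|\cdot|$. The minimum is attained
with at most $d$ terms. Rounding the $c_i$ down gives
$\bar T(v)\le\gamma_\ell(v)+C|v|/\ell+C\ell$. For a lower bound, take
$r=\ell^3$, sum \eqref{eq:chain}, and apply \eqref{eq:conc} at scale $\ell$ to
each step. We obtain
\[
 |\bar T(v)-\gamma_\ell(v)|\le C\ell^{-1/4}|v|+C\ell,\qquad|v|\le\ell^3 .
\]
For $\ell\le\ell'\le\ell^2$, comparison on the lattice sphere $|v|=\ell^3$ gives
$|\gamma_\ell-\gamma_{\ell'}|\le C\ell^{-1/4}|\cdot|$. Hence $\gamma_\ell$
converges, at this rate, to a norm $\gamma$. Taking $\ell=\lceil\sqrt r\,\rceil$
gives $|\bar T(v)-\gamma(v)|\le Cr^{7/8}$ for $|v|\le r$.

Thus $|T(x,y)-\gamma(x-y)|\le r^{0.9}/2$ with overwhelming probability. By
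\eqref{eq:box}, the same holds up to an error $1$ for $G_{B(x,r^2-1)}$, which
depends only on the potential in that ball. Finally, \eqref{eq:cond} transfers
the estimate back to $G$ under $\Prob_{B(x,r^2)}$.
\end{proof}

\section{Level sets of the Green function}\label{sec:level}

Fix $o,o'\in O$ and put $f(v)=T(o,o'+v)$ for $v\in\Z^d$. By \eqref{eq:FM}, we can
fix a large $K$ such that $\gamma\ge3|\cdot|/K$ and
\begin{equation}\label{eq:far}
 \Prob\bigl(f(v)\le3|v|/K\bigr)\le Ce^{-c|v|}.
\end{equation}

\begin{lemma}[Size of a level set]\label{lem:count}
We have $\mathcal N(t):=\sum_v\E\,\omega(f(v)-t)\le C(1+|t|)^{d-1}$, and
\begin{equation}\label{eq:count}
 \lim_{k\to\infty}\limsup_{R\to\infty}\Bigl|\frac1{kR^{d+1}}
 \sum_vv_1^2\,\Prob\bigl(R<f(v)\le R+k\bigr)-\mathcal I\Bigr|=0 .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: level sets are almost parallel.}
Let $r$ be large, $t\ge20r$, $\Delta=r^{0.95}$ and $\kappa=\log^2r$. The set
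$\mathcal A=\{v:f(v)\le t\}$ is almost surely finite. Let $\mathsf d(u)$ be the
$\gamma$-distance from $u\in\R^d$ to $\mathcal A$. Call $v$ \emph{irregular} if
one of the numbers $\mathsf d(v)$, $f(v)-t$ lies in $[r/2,2r]$ and they differ
by more than $\Delta$. We claim that
\begin{equation}\label{eq:irregular}
 \E\#\{\text{irregular }v\}\le Cr^{-10}\mathcal N(t).
\end{equation}

Put $x=o'+v$. Let $\mathcal G_v$ be the event that, whenever
$\gamma(y-x)\le4r$, $y'\sim y$ and $z\in\{o,x\}$,
\[
 |T(x,y)-\gamma(y-x)|\le\tfrac\Delta{10},\quad
 |T(o,x)-T(o,y)|\le T(x,y)+\kappa,\quad|T(z,y)-T(z,y')|\le\kappa .
\]
By Lemma~\ref{lem:site} and Proposition~\ref{prop:shape}, it has overwhelming
probability under $\Prob_B$, where $B=B(x,Cr^2)$. Assume $\mathcal G_v$. If
$\gamma(v)\le3r$, then $v\in\mathcal A$ and $v$ is not irregular. Otherwise:
\begin{enumerate}
\item[(a)] if $\mathsf d(v)\le4r$, then $f(v)-t\le\mathsf d(v)+\Delta/4$;
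\item[(b)] for $0\le b\le3r$, there is $u\in\Z^d$ with $\gamma(u-v)\le b$ and
$f(u)\le f(v)-b+\Delta/4$.
\end{enumerate}
For (b), use \eqref{eq:geodesic} with $\mathcal D=\{y:\gamma(y-x)\le b\}$ and
$z=o$, and then move within a fiber. If $\mathsf d(v)\in[r/2,2r]$, take
$b=\mathsf d(v)-1$. Then $u\notin\mathcal A$, so $f(v)-t>\mathsf d(v)-\Delta$.
If $f(v)-t\in[r/2,2r]$, take $b=f(v)-t+\Delta/4$. Then $u\in\mathcal A$, so
$\mathsf d(v)\le b$. In both cases (a) shows that $v$ is not irregular.

An irregular $v$ also satisfies
$|f(v)-t|\le Z:=2r+\max_{\gamma(u-v)\le2r}|f(u)-f(v)|$. Its indicator is
therefore at most $\one_{\mathcal G_v^c}(1+Z)^p\omega(f(v)-t)$. By
Lemma~\ref{lem:site}(ii), each moment of $Z$ under $\E_B$ is bounded by a power
of $r$. Now \eqref{eq:tilt} gives \eqref{eq:irregular}.

\step{Step 2: Kneser's inequality.}
Let $\phi:\R^d\to[1,\infty)$ be bounded and Lipschitz. Let $a(u)$ be the point
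of $\mathcal A$ nearest to $u$, with ties broken by a fixed order. Define
\[
 \mathcal U(J)=\sum_v\phi(v/R)\,\Prob(f(v)\in J),\qquad
 \mathcal W(J)=\E\int\phi(a(u)/R)\,\one\{\mathsf d(u)\in J\}\,du .
\]
Let $u'$ lie on the segment from $a(u)$ to $u$. By the triangle inequality,
$a(u)$ is nearest to $u'$, and every point nearest to $u'$ is nearest to $u$.
Hence $a(u')=a(u)$, so each cell $\{a(\cdot)=a\}$ is star-shaped about $a$.
Polar coordinates in each cell show that $\mathcal W$ has density
$b^{d-1}\vartheta(b)$ on $b>0$, with $\vartheta$ nonincreasing.

For an interval $J\subset[r/2,2r]$, let $J^+$ and $J^-$ be obtained by moving
both ends outward, respectively inward, by $2\Delta$. Comparing lattice points
with unit cubes and using \eqref{eq:irregular}, we get
\begin{align*}
 \mathcal U(t+J)&\le(1+Cr/R)\,\mathcal W(J^+)+Cr^{-10}\mathcal N(t),\\
 \mathcal W(J^-)&\le(1+Cr/R)\,\mathcal U(t+J)+Cr^{-10}\mathcal N(t).
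\end{align*}
Let $J_1,J_2\subset[0.9R,1.1R]$ be adjacent intervals with lengths in $[k,2k]$,
with $J_1$ on the left, where $k$ is large and $k\le R^{0.95}$. Choose
$r=k^{1.02}$, and choose $t$ so that $t+r$ is their common endpoint. The ratios
$k/r$, $\Delta/k$ and $r/R$ are at most $k^{-1/50}$. The interval $(J_1-t)^-$
lies to the left of $(J_2-t)^+$, so the monotonicity of $\vartheta$ gives
\begin{equation}\label{eq:kneser}
 \frac{\mathcal U(J_2)}{|J_2|}\le(1+Ck^{-1/50})\frac{\mathcal U(J_1)}{|J_1|}
 +Ck^{-10}\mathcal N^*,\qquad\mathcal N^*=\sup_{[R/2,2R]}\mathcal N .
\end{equation}

\step{Step 3: iteration.}
Let $\Theta(\phi)$ be the derivative of $b\mapsto\int_{\gamma\le b}\phi$ at
$b=1$. Suppose that $|J|\ge R^{0.95}$ and that $J$ lies within $CR^{0.95}$ of
$R$. Then Proposition~\ref{prop:shape} and \eqref{eq:far} give
$\mathcal U(J)/|J|=(\Theta(\phi)+o(1))R^{d-1}$. Starting from $(R,R+k]$, attach
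intervals of lengths $2k,4k,\ldots$ until the length first reaches $R^{0.95}$.
By \eqref{eq:kneser}, attaching them on the left gives an upper bound, and
attaching them on the right gives a lower bound. Thus, for fixed large $k$ and
$R\to\infty$,
\begin{equation}\label{eq:iterate}
 \bigl|k^{-1}\mathcal U((R,R+k])-\Theta(\phi)R^{d-1}\bigr|
 \le(Ck^{-1/50}+o(1))R^{d-1}+Ck^{-10}\mathcal N^* .
\end{equation}

\step{Step 4: absorbing the error.}
Put $\beta(t)=(1+|t|)^{d-1}+\epsilon(1+|t|)^d$. By \eqref{eq:far},
$P=\sup\mathcal N/\beta$ is finite. Use \eqref{eq:iterate} with $\phi=1$ for
large $t$, and \eqref{eq:far} for all other $t$. This gives
\[
 \sum_v\Prob(t<f(v)\le t+1)\le(C_k+Ck^{-9}P)\,\beta(t),
\]
with constants independent of $\epsilon$. Since
$\beta(t+j)\le(1+|j|)^d\beta(t)$, summation against $\omega(j)$ gives
$P\le C_k'+C'k^{-9}P$. For a fixed large $k$, this yields $P\le2C_k'$. Letting
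$\epsilon\downarrow0$ proves the bound on $\mathcal N$. Finally, subtract
\eqref{eq:iterate} for $\phi=1$ from \eqref{eq:iterate} for
$\phi=1+\min\{u_1^2,K^2\}$. The values of $\Theta$ differ by $\mathcal I$, and
the sites with $|v|>KR$ are negligible. This proves \eqref{eq:count}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:level}]
Abbreviate $T=T(o,z)$ and $S=S(o,z)$. Lemma~\ref{lem:count} gives, for any
variables $Y_z$,
\begin{equation}\label{eq:sumtilt}
 \sum_z\E\bigl[|Y_z|\,\omega(T-t)\bigr]\le C(1+|t|)^{d-1}\sup_z\E_{\Q_{z,t}}|Y_z| .
\end{equation}
By \eqref{eq:local}, $\E\omega(S-R)\le C\E\omega(T-R)$. Hence
\begin{equation}\label{eq:Ssum}
 \sum_z\E\,\omega(S-R)\le CR^{d-1},\qquad
 \sum_{|z|>KR}|z|^2\,\E\,\omega(S-R)\le C,
\end{equation}
where the second bound uses \eqref{eq:far} and $p=d+3$. This proves the first
assertion. It also shows that we may restrict \eqref{eq:mu} to
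$\sqrt R\le|z|\le KR$.

Let $\chi$ be Lipschitz with compact support, and put
$\chi_k=k^{-1}\chi(\cdot/k)$. For all real $a,b,u$,
\begin{equation}\label{eq:lip}
 |\chi_k(a)-\chi_k(b)|\le Ck^{-2}|a-b|\,(1+|a-u|+|b-u|)^p
 \sum_{j\in\Z,\ |j|\le Ck}\omega(u-j).
\end{equation}
We use this with $u=T-R$, together with \eqref{eq:sumtilt} and
Lemma~\ref{lem:tilt}. In $\int\chi_k\,d\mu_R$, replacing $S$ by $T$ costs
$O(1/k)$. Replacing $w_ow_z$ by $w_o^Lw_z^L$ costs $O(e^{-cL})$. Let
$B=B(o,L)\cup B(z,L)$. Replacing $T$ by $\E_BT$ costs $O_L(1/k)$, by
Lemma~\ref{lem:site}(iii). The variables $w_o^L$, $w_z^L$ and $\E_BT$ are
independent, so the expectation factors. We then restore $T$ at the same cost.

Apply \eqref{eq:count} on intervals of length $\sqrt k$, and sum over $o,o'$
using \eqref{eq:dos}. Letting $R$, $k$ and $L$ tend to infinity in this order
gives $\int\chi_k\,d\mu\to n^2\mathcal I\int\chi$, uniformly over limit points.
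Approximate $\one_{[0,1]}$ from above and below. Since every translate of a
limit point is a limit point, the second assertion follows.
\end{proof}

\section{Stretching the Green function}\label{sec:stretch}

Fix $o$ and $z$, and put $\psi=G\delta_z$. The stretch is singular where $\psi$
nearly vanishes, where $G$ is large, and where the potential is close to
$V_\pm$. We first show that such sites form small clusters.

\subsection{Singular sites}
Let $\mathcal E_y$ be independent exponential variables of mean one, independent
of $V$. In this section, $\Prob_B$ and $\Q$ also integrate over them. Put
\[
 u_y=\sum_{y'\sim y}\Bigl|\frac{\psi_{y'}}{\psi_y}\Bigr|
 +\frac1{V_y-V_-}+\frac1{V_+-V_y}.
\]
Call $y$ \emph{singular} if $\delta(1+u_y+e^{\xi_y})\ge\mathcal E_y$. Let
$\varrho_y$ be one plus the largest diameter of a connected component of
$\bigcup_{x\text{ singular}}B(x,1)$ that meets $B(y,1)$. If there is none, put
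$\varrho_y=1$.

\begin{lemma}[Small clusters]\label{lem:cluster}
There is $\delta>0$ such that $\E_\Q\varrho_y^q\le C_q$ for every $q$, uniformly
in $y,z,t$.
\end{lemma}

\begin{proof}
Let $\ell_{j+1}=\lceil\ell_j^{3/2}\rceil$, with $\ell_0$ large. Call $y$
\emph{$j$-bad} if
\[
 (2+2^{-j})\,\delta\,\bigl(1+u_y+\exp\xi_y^{\ell_j}\bigr)\ge\mathcal E_y .
\]
Let $\mathcal C_j(x)$ be the event that $B(x,2\ell_j)$ contains a chain of
$j$-bad sites with steps at most $3$ and diameter at least $\ell_j$. Put
$q_j=\sup_{x,z}\|\Prob_{B(x,4\ell_j)}(\mathcal C_j(x))\|_\infty$.

On $\mathcal C_{j+1}(x)$, choose two sites $x_1,x_2$ of the chain at distance at
least $\ell_{j+1}$, and put $B_i=B(x_i,4\ell_j)$. Order them so that
$\max_{B_2}|\psi|\le\max_{B_1}|\psi|$. There are at most $\ell_j^C$ ordered
pairs. For a fixed pair, resample the potential in $B_2$, and denote the
resulting objects by $V',G',\psi'$. By \eqref{eq:cond},
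Lemma~\ref{lem:site}(ii) and \eqref{eq:local}, the bounds
\[
 \max_{B_1\times B_2}|G'|\le e^{-c\ell_{j+1}},\qquad
 \min_{B_1}|\psi|\ge e^{-\ell_j^{5/4}}\max_{B_1}|\psi|,\qquad
 \max_{y\in B_1\cup B_2}|\xi_y^{\ell_{j+1}}-\xi_y^{\ell_j}|\le e^{-c\ell_j}
\]
fail with probability at most $\exp(-\ell_j^{1/5})$, conditionally on the
potential outside $B(x,4\ell_{j+1})$. Since $\psi'-\psi=-G'(V'-V)\psi$, these
bounds and our ordering give $\psi'/\psi=1+O(e^{-\ell_j})$ on $B_1$. The factor
$2+2^{-j}$ absorbs these errors. Thus $\mathcal C_j(x_1)$ holds for $V'$, and
$\mathcal C_j(x_2)$ holds for $V$. The first event does not involve the values
of $V$ or $\mathcal E$ in $B_2$. Integrating these first gives
\[
 q_{j+1}\le\ell_j^C\bigl(q_j^2+\exp(-\ell_j^{1/5})\bigr).
\]
Fix $\ell_0$ large. By Lemma~\ref{lem:site}(ii), $q_0\to0$ as
$\delta\downarrow0$. Since $(3/2)^{3/2}<2$, induction gives
$q_j\le\exp(-\log^{3/2}\ell_j)$ for small $\delta$.

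If $\varrho_y>5\ell_j$, then either $\mathcal C_j(y)$ holds or
$\xi_x>\xi_x^{\ell_j}+\log2$ for some $x\in B(y,2\ell_j)$. By
Lemma~\ref{lem:tilt}, both events have $\Q$-probability $O(\ell_j^{-D})$ for
every $D$.
\end{proof}

\subsection{The perturbation and its cost}

\begin{lemma}[Opposite stretches]\label{lem:stretch}
Let $d\le2$. Fix $L,\tau,\epsilon>0$ and a Lipschitz function $\chi\ge0$ with
compact support. Put
\[
 Y_u=w_o^Lw_z^L\,\chi\bigl(T(o,z)+\xi_o^L+\xi_z^L+u-t\bigr).
\]
For all sufficiently large $|z|$, uniformly in $t\in\R$,
\[
 \E Y_\tau+\E Y_{-\tau}\ge2\,\E Y_0-\epsilon\,\E\,\omega(T(o,z)-t).
\]
\end{lemma}

\begin{proof}
Take $m$ large and $|z|\ge2m$. Put $\Lambda=B(o,m+1)$ and $\Lambda_0=B(o,m)$.
Constants may depend on $L,\tau,\chi,\delta$, but not on $m,z,t$.

\step{Step 1: coordinates.}
Condition on the potential outside $\Lambda$. The Schur formula gives
\[
 G|_\Lambda=(V_\Lambda-\Sigma)^{-1},\qquad
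 \psi_\Lambda=(V_\Lambda-\Sigma)^{-1}\mathsf s,
\]
with $\Sigma$ and $\mathsf s$ fixed by the conditioning. This passes to infinite
volume because the matrices $\Sigma$ are tight, by \eqref{eq:apriori}. On
$\Lambda_0$, the vector $\mathsf s$ vanishes and the rows of the symmetric matrix
$\Sigma$ are those of $E-A$. Almost surely $\psi$ has no zeros, so we can
recover $V_y=(\Sigma\psi+\mathsf s)_y/\psi_y$. Differentiation gives
\[
 dV_\Lambda=|\det(V_\Lambda-\Sigma)|\prod_{y\in\Lambda}\frac{d\psi_y}{|\psi_y|}.
\]
For $y\in\Lambda_0$, put $U_y=u_y+(1+\sum_{x\in\Lambda}G(x,y)^2)^{1/2}$. Call $y$
\emph{marked} if $\delta U_y\ge\mathcal E_y$, and \emph{free} otherwise. Marked
sites are singular. With respect to $\prod d\psi_y/|\psi_y|$, the joint density
of $\psi_\Lambda$ and the marked set $\mathcal B$ is
\begin{equation}\label{eq:density}
 P(\psi,\mathcal B)=|\det(V_\Lambda-\Sigma)|\prod_{y\in\Lambda}\rho(V_y)
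 \prod_{y\text{ free}}e^{-\delta U_y}\prod_{y\in\mathcal B}(1-e^{-\delta U_y}).
\end{equation}
The reference measure is invariant under $\psi\mapsto e^h\psi$ for every fixed $h$.

\step{Step 2: the stretch.}
Set
\[
 g_y=\tau\min\Bigl\{1,\frac{\log_+(m/(2|y|))}{\log(m^{0.1}/2)}\Bigr\},\qquad
 \eta_y=\frac1{(m^{0.9}+|y|)\log m}.
\]
Then $|\nabla g|\le C\eta$. Since $d\le2$,
\begin{equation}\label{eq:capacity}
 \sum_{y\in\Lambda}\eta_y^2\le\frac C{\log m},\qquad
 |\Lambda|\max_y\eta_y^3\le Cm^{-0.7}.
\end{equation}
On each component of $\bigcup_{y\in\mathcal B}B(y,1)$, let $h$ be the maximum of
$g$ over that component. Elsewhere put $h=g$. Thus $h$ depends only on
$\mathcal B$. Fix a small $\epsilon_0>0$, and call $\mathcal B$ \emph{admissible}
if all components have diameter at most $m^{\epsilon_0}$. In that case $h=\tau$
on $B(o,m^{0.9})$, $h=0$ outside $B(o,m-1)$, and
$|h_{y'}-h_y|\le C\varrho_y\eta_y$ for $y'\sim y$.

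Along $e^{\theta h}\psi$, $|\theta|\le1$, the potential changes only in
$\Lambda_0$, where
\begin{equation}\label{eq:flow}
 V_y(\theta)=E-\sum_{y'\sim y}e^{\theta(h_{y'}-h_y)}\frac{\psi_{y'}}{\psi_y}.
\end{equation}
It is unchanged on $B(o,L)\cup B(z,L)$, while $T(o,z)$ decreases by
$\theta\tau$. Hence $Y_{\pm\tau}(e^{\pm h}\psi)=Y_0(\psi)$. Put
$\mathcal L(\theta)=\log P(e^{\theta h}\psi,\mathcal B)$, with $\mathcal B$ held
fixed. Change variables separately for each admissible $\mathcal B$, and use the
inequality between the arithmetic and geometric means. This gives
\begin{equation}\label{eq:pfister}
 \E Y_\tau+\E Y_{-\tau}\ge2\,\E\Bigl[Y_0\,\one\{\mathcal B\text{ admissible}\}\,
 e^{(\mathcal L(1)+\mathcal L(-1)-2\mathcal L(0))/2}\Bigr].
\end{equation}

\step{Step 3: the cost.}
Put $X_y=\varrho_y(1+\mathcal E_y)$. For $x,y\in\Lambda$, let
$\Gamma_{xy}=|G(x,y)|$ if $x$ or $y$ is free, and let $\Gamma_{xy}=0$ otherwise.
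Then $\Gamma_{xy}\le\min\{|G(x,y)|,(\mathcal E_x+\mathcal E_y)/\delta\}$.
Lemma~\ref{lem:cluster}, \eqref{eq:cond} and \eqref{eq:tilt} give, for every $q$,
\begin{equation}\label{eq:moments}
 \|X_y\|_{L^q(\Q)}\le C_q,\qquad\|\Gamma_{xy}\|_{L^q(\Q)}\le C_qe^{-c_q|x-y|}.
\end{equation}
Let $\mathcal G$ be the event that all $X_y$, $y\in\Lambda$, and all row sums of
$\Gamma$ are at most $m^{\epsilon_0}$. Then $\Q(\mathcal G)\to1$ as $m\to\infty$,
and $\mathcal B$ is admissible on $\mathcal G$. We work on this event.

At a marked site, $V_y$ and $u_y$ do not depend on $\theta$. At a free site,
$u_y\le\mathcal E_y/\delta$. So \eqref{eq:flow} keeps $V_y(\theta)$ at distance
at least $c/X_y$ from $V_\pm$, and for $1\le j\le3$,
\[
 |\partial_\theta^jV_y|\le C(X_y\eta_y)^j,\qquad
 |\partial_\theta^ju_y|\le C(X_y^3\eta_y)^j .
\]
On $\Lambda$ we have
\[
 \dot G=-G\dot VG,\qquad\ddot G=2G\dot VG\dot VG-G\ddot VG,\qquad
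 \partial_\theta\log|\det(V_\Lambda-\Sigma)|=\Tr G\dot V .
\]
Every entry of $G$ in these formulas and their derivatives has a free index.
The functions $\log\rho$, $\mathbf v\mapsto(1+\|\mathbf v\|^2)^{1/2}$ and
$U\mapsto\log(1-e^{-\delta U})$, $U\ge1$, have bounded first and second
derivatives. With $\mathsf D=\operatorname{diag}(X_y\eta_y)$, we obtain
\begin{equation}\label{eq:second}
 \begin{aligned}
 |\mathcal L''(0)|\le{}&C\sum_yX_y^6\eta_y^2
 +C\Tr\bigl(\Gamma\mathsf D^2+\Gamma\mathsf D\Gamma\mathsf D\bigr)\\
 &+C\sum_{x,y}\Bigl[(\Gamma\mathsf D\Gamma)_{xy}^2
 +(\Gamma\mathsf D^2\Gamma+\Gamma\mathsf D\Gamma\mathsf D\Gamma)_{xy}\Bigr].
 \end{aligned}
\end{equation}
By H\"older, \eqref{eq:moments} and \eqref{eq:capacity}, the right side has
$\Q$-expectation at most
$C\sum_{x,y}\eta_x\eta_ye^{-c|x-y|}\le C/\log m$.

The Neumann series shows that $V_\Lambda(\theta)-\Sigma$ stays invertible for
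$|\theta|\le1$. It also shows that the absolute row sums of $G(\theta)-G$ are at
most $m^{C\epsilon_0}\max\eta$. Therefore \eqref{eq:second} bounds
$|\mathcal L''(\theta)|$ as well, up to an additive error
$C|\Lambda|m^{C\epsilon_0}\max\eta^3$. This error tends to zero if $\epsilon_0$
is small.

It follows that $\mathcal L(1)+\mathcal L(-1)-2\mathcal L(0)\to0$ in
$\Q$-probability as $m\to\infty$, uniformly in $z$ and $t$. By \eqref{eq:local},
$Y_0/\omega(T(o,z)-t)$ is bounded in $L^2(\Q)$. The lemma now follows from
\eqref{eq:pfister} and Cauchy--Schwarz.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stretch}]
Apply Lemma~\ref{lem:stretch} with $t=R$. Multiply by $R^{-d-1}z_1^2$, and sum
over $o$ and over $\sqrt R\le|z|\le KR$. By Lemma~\ref{lem:count}, the total
error is $O(\epsilon)$. Removing the superscripts $L$ costs $O(e^{-cL})$, by
\eqref{eq:local}, \eqref{eq:sumtilt} and \eqref{eq:lip} with $k=1$. Hence, for
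every limit point $\mu$, the function $a(u)=\int\chi(t+u)\,\mu(dt)$ satisfies
\[
 a(\tau)+a(-\tau)\ge2a(0).
\]
The same holds for every translate of $\chi$, so the continuous function $a$ is
convex. It is bounded by Proposition~\ref{prop:level}. Therefore it is constant,
and $\mu$ is translation invariant.
\end{proof}

\section{Reduction to two levels}\label{sec:two}

Let $\nu=e^{-R}$. On the half-plane $\{\lambda<\lambda'\}$, define a positive
measure $\mathcal M_\nu$ by
\[
 \int f\,d\mathcal M_\nu=\frac1{\nu^2R^{d+1}}\int
 f\Bigl(\frac{\lambda-E}\nu,\frac{\lambda'-E}\nu\Bigr)
 \frac{d\mathcal M}{(\lambda'-\lambda)^2}.
\]
Let $\lambda_-\le\lambda_+$ be the eigenvalues of
$\mathsf m=\left(\begin{smallmatrix}e_1&u\\u&e_2\end{smallmatrix}\right)$, and put
\[
 \mathcal K_f(u)=\frac12\int_{\R^2}f(\lambda_-,\lambda_+)\,
 \frac{u^2}{(\lambda_+-\lambda_-)^2}\,de_1\,de_2 .
\]

\begin{lemma}[Smooth energy windows]\label{lem:two}
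Let $f(\lambda,\lambda')=g_1(\lambda)g_2(\lambda')$, where $g_i\in C_c^\infty(\R)$
and $\supp g_1$ lies strictly to the left of $\supp g_2$. Then
\[
 \int f\,d\mathcal M_\nu=\int\mathcal K_f(e^{-t})\,\mu_R(dt)+o(1).
\]
\end{lemma}

\begin{proof}
The function $\mathcal K_f$ is even, Lipschitz, compactly supported and
$O(u^2)$. In particular, $|\mathcal K_f(e^{-t})|\le C\omega(t)$. Write
$\tilde g_i=g_i((\cdot-E)/\nu)$ and $\mathcal Q=\nu^2R^{d+1}\int f\,d\mathcal M_\nu$.
Put $\kappa=\log^2R$ and $\varepsilon=e^{-c\kappa^2}$, where $c$ may decrease from
line to line.

\step{Step 1: finite volume.}
For polynomials $P_1,P_2$, the Leibniz rule for $i[\,\cdot\,,x_1]$ gives
\[
 \sum_{o,z}z_1^2\,\E\bigl[P_1(H)(o,z)P_2(H)(z,o)\bigr]
 =\int\prod_{i=1}^2\frac{P_i(\lambda)-P_i(\lambda')}{\lambda-\lambda'}\,d\mathcal M .
\]
This extends to smooth functions by $C^1$ approximation. Since
$\tilde g_1\tilde g_2=0$,
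\[
 \mathcal Q=-\frac12\sum_{o,z}z_1^2\,
 \E\bigl[\tilde g_1(H)(o,z)\,\tilde g_2(H)(z,o)\bigr].
\]
Let $N=\lceil R^{3/2}\rceil$, and let $H_N$ be the periodic operator on $B(o,N)$.
Distances on this torus are periodic. Use the Helffer--Sj\"ostrand formula,
\eqref{eq:FM}, \eqref{eq:box} and the bound $|\Im\zeta|^{-1}$ on resolvents. They
give
\[
 \E|\tilde g_i(H)(o,z)|\le\nu^{-C}e^{-c|z|},\qquad
 \E|(\tilde g_i(H)-\tilde g_i(H_N))(o,z)|\le\nu^{-C}e^{-cN}.
\]
So we may replace $H$ by $H_N$, with error $o(\nu^2)$.

The eigenvalues $E_j$ of $H_N$ are almost surely simple. Let $\psi_j$ be its real
normalized eigenvectors, and set
\begin{align*}
 D_{jk}&=-\frac12\sum_{x,y}|x_1-y_1|^2(\psi_j\psi_k)(x)(\psi_j\psi_k)(y),\\
 W_{jk}(y,z)&=\psi_j(y)\psi_k(z)-\psi_j(z)\psi_k(y).
\end{align*}
Then $|D_{jk}|\le N^2$, and $\frac12\sum_{y,z}W_{jk}(y,z)^2=1$ for $j\ne k$.
Inserting this identity and using translation invariance gives
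\[
 \mathcal Q=\frac12\sum_{o\in O}\sum_{z\ne o}\E\mathcal Q_{oz}+o(\nu^2),\qquad
 \mathcal Q_{oz}=\sum_{j,k}\tilde g_1(E_j)\tilde g_2(E_k)D_{jk}W_{jk}(o,z)^2 .
\]
Minami's lemma \cite{Mi}, \cite[Lemma~1]{GV} gives
$\E_{\{o,z\}}\det\bigl(\Im G_N(E+i\nu)|_{\{o,z\}}\bigr)\le\pi^2\|\rho\|_\infty^2$.
By the Cauchy--Binet formula,
\begin{equation}\label{eq:minami}
 \E_{\{o,z\}}\sum_{j,k}|\tilde g_1(E_j)\tilde g_2(E_k)|\,W_{jk}(o,z)^2\le C\nu^2 .
\end{equation}

\step{Step 2: the two wells.}
Let $H'$ be $H_N$ with $o$ and $z$ removed. For $y\in\{o,z\}$, let $\phi_y$ equal
$\delta_y$ on $\{o,z\}$ and solve $(H_N-E)\phi_y=0$ elsewhere. Let $\Omega$ be the
event that
\[
 \|(H'-E)^{-1}\|\le e^\kappa,\qquad
 |\phi_y(x)|\le e^{C\kappa-c|x-y|}\quad\text{for all }x\text{ and }y\in\{o,z\}.
\]
It does not involve $V_o,V_z$. We claim that it has overwhelming probability at
scale $R$. The first bound follows from \eqref{eq:apriori}. For the second, write
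\[
 \mathsf h=\bigl(G_N|_{\{o,z\}}\bigr)^{-1}
 =\begin{pmatrix}V_o-\alpha_o&b\\b&V_z-\alpha_z\end{pmatrix},
\]
where $\alpha_o,\alpha_z,b$ do not depend on $V_o,V_z$. Then
$\|\mathsf h\|\le Ce^\kappa$, $b=-G_N(o,z)\det\mathsf h$ and
$\phi_y=\sum_{y'}\mathsf h_{y'y}G_N\delta_{y'}$. The claim follows from the decay
of $G_N$.

By \eqref{eq:minami}, the events $\Omega^c$ contribute $o(\nu^2)$ in total. On
$\Omega$, an eigenvector $\psi$ with eigenvalue $E+\nu\lambda$, $|\lambda|\le C$,
satisfies
\begin{equation}\label{eq:span}
 \psi=\psi(o)\phi_o+\psi(z)\phi_z+\nu\lambda(H'-E)^{-1}\psi ,
\end{equation}
where the inverse acts as zero on $\{o,z\}$. The last term is $O(\varepsilon)$.
If $|z|\le\kappa^2$, this gives $|D_{jk}|\le C\kappa^4$. Such $z$ contribute
$O(\nu^2\kappa^C)$, which is negligible.

\step{Step 3: the effective matrix.}
Let $|z|>\kappa^2$, and work on $\Omega$. Put $Z_y=\|\phi_y\|^2\in[1,e^{C\kappa}]$,
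and let $\Phi$ have columns $\hat\phi_y=\phi_y/\sqrt{Z_y}$. Then
$\|\hat\phi_o\hat\phi_z\|_1=O(\varepsilon)$ and $\Phi^T(H_N-E)\Phi=\nu\mathsf m$,
where
\[
 e_1=\frac{V_o-\alpha_o}{\nu Z_o},\qquad e_2=\frac{V_z-\alpha_z}{\nu Z_z},\qquad
 u=\frac b{\nu\sqrt{Z_oZ_z}} .
\]
Write the first two terms of \eqref{eq:span} as $\Phi\beta$. The columns of
$(H_N-E)\Phi$ are supported on $\{o,z\}$, so the eigenvalue equation gives
$\mathsf m\beta=\lambda\beta+O(\varepsilon)$. Orthonormal eigenvectors give
vectors $\beta$ that are orthonormal up to $O(\varepsilon)$. Hence there are at
most two such eigenvectors, and if there are two, then $\|\mathsf m\|\le C$.

Conversely, let $\mathsf m\beta=\lambda\beta$ with $\|\beta\|=1$ and
$|\lambda|\le C$. Apply $H_N-E-\nu\lambda$ to
$\Phi\beta+\nu\lambda(H'-E)^{-1}\Phi\beta$. The result is $O(\nu^2e^\kappa)$ off
$\{o,z\}$, and its image under $\Phi^T$ is $O(\nu\varepsilon)$. So its norm is
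$O(\nu\varepsilon)$, and $H_N$ has an eigenvalue $E+\nu(\lambda+O(\varepsilon))$.

Suppose that $\mathcal Q_{oz}$ or $f(\lambda_-,\lambda_+)$ is nonzero. Then
$\lambda_+-\lambda_-\ge c$, and the two eigenpairs of $H_N$ correspond to those
of $\mathsf m$ up to $O(\varepsilon)$. Consequently,
\[
 W_{jk}(o,z)^2=\frac{1+O(\varepsilon)}{Z_oZ_z},\qquad
 \psi_j\psi_k=\pm\frac u{\lambda_+-\lambda_-}
 \bigl(\hat\phi_o^2-\hat\phi_z^2\bigr)+O_{\ell^1}(\varepsilon).
\]
The probability vector $\hat\phi_y^2$ has mass $O(\varepsilon)$ outside
$B(y,\kappa^2)$. Thus, in all cases,
\[
 Z_oZ_z\,\mathcal Q_{oz}=f(\lambda_-,\lambda_+)\frac{u^2}{(\lambda_+-\lambda_-)^2}
 \bigl(z_1^2+O(N\kappa^2)\bigr)+O(\varepsilon)\one\{\|\mathsf m\|\le C\}.
\]
We integrate this using $dV_o\,dV_z=\nu^2Z_oZ_z\,de_1\,de_2$. On the domain of
integration, $V_y=\alpha_y+O(\varepsilon)$.

\step{Step 4: return to infinite volume.}
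If $|z|>KR$ and $K$ is large, then $u=O(\varepsilon)$. For $\kappa^2<|z|\le KR$,
we express $\alpha_y$ and $u$ through $G$, evaluated at the original potential.
With overwhelming probability,
\[
 \|(G_N-G)\delta_y\|\le e^{-cN},\qquad|T(y,y)|\le\kappa,\qquad G(o,z)=O(\varepsilon)
 \qquad(y\in\{o,z\}).
\]
Inverting the $2\times2$ matrix gives
\[
 \alpha_y=a_y+O(\varepsilon),\qquad
 Z_y=\frac{(1+O(\varepsilon))\,e^{2\xi_y}}{G(y,y)^2},\qquad
 |u|=(1+O(\varepsilon))\,e^{R-S(o,z)}+O(\varepsilon).
\]
Lemma~\ref{lem:site}(iv) lets us replace the densities $\rho(V_y)$ by $w_y$.
For every $D$, we obtain
\[
 \frac{\E\mathcal Q_{oz}}{2\nu^2}
 =z_1^2\,\E\bigl[w_ow_z\mathcal K_f(e^{R-S(o,z)})\bigr]
 +O(N\kappa^2)\,\E\,\omega(S(o,z)-R)+O(R^{-D}).
\]
Sum over $o$ and $z$. By \eqref{eq:Ssum}, the error is
$O(N\kappa^2R^{d-1})=o(R^{d+1})$, and the omitted values of $z$ are negligible in
$\mu_R$.
\end{proof}

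\begin{proof}[Proof of Proposition~\ref{prop:two}]
By \eqref{eq:sigma}, $\mathfrak r(R)=\pi\int f_0\,d\mathcal M_\nu$, where
\[
 f_0(\lambda,\lambda')=(\lambda'-\lambda)\,\one\{\lambda\le0<\lambda'\le\lambda+1\}.
\]
Lemma~\ref{lem:two} and Proposition~\ref{prop:level} bound $\mathcal M_\nu$ on
compact subsets of the half-plane, uniformly for small $\nu$. Apply this bound
at frequency $2^{-j}\nu$. It shows that the region
$2^{-j-1}<\lambda'-\lambda\le2^{-j}$ contributes at most $C8^{-j}(1+j)^{d+1}$ to
$\int f_0\,d\mathcal M_\nu$.

Take a sequence along which $\mu_R\to\mu$. By Lemma~\ref{lem:two},
$\mathcal M_\nu$ converges vaguely to the measure
$f\mapsto\int\mathcal K_f(e^{-t})\,\mu(dt)$. This measure does not charge the
discontinuities of $f_0$, since for each $u$ they correspond to a null set of
$(e_1,e_2)$. With the dyadic bound, we get
$\mathfrak r(R)\to\pi\int\mathcal K_{f_0}(e^{-t})\,\mu(dt)$.

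To compute $\mathcal K_{f_0}$, use the variables $y=e_1-e_2$ and $(e_1+e_2)/2$.
The second ranges over an interval of length
$\lambda_+-\lambda_-=\sqrt{y^2+4u^2}$. Hence
\[
 \mathcal K_{f_0}(u)=\frac{u^2}2\int\one\{y^2+4u^2\le1\}\,dy=u^2\sqrt{(1-4u^2)_+},
\]
and $\mathcal K_{f_0}(e^{-t})=\mathsf K(t)$. Along the same sequence,
$\int\mathsf K\,d\mu_R\to\int\mathsf K\,d\mu$. Every sequence has such a
subsequence, so the proposition follows.
\end{proof}

\end{document}
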